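# A local limit theorem for the Littlewood–Richardson rule

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies a random irreducible component of the tensor product of two large irreducible representations of $U(N)$. The macroscopic shape of its highest weight is known to be governed by free additive convolution. We show that at every point where this convolution is smooth, the highest weight, viewed on the scale of single boxes, converges to the discrete sine process. The convergence holds at a fixed location, and nothing is assumed about the microscopic structure of the two factors. Applications include: (i) the same theorem for outer products of representations of symmetric groups, and (ii) local limit theorems for products of several factors and for the square of the staircase representation.

## 1. Introduction

The Littlewood–Richardson coefficients $c^\nu_{\lambda\mu}$ are the multiplicities in the tensor product $V_\lambda\otimes V_\mu=\bigoplus_\nu c^\nu_{\lambda\mu}V_\nu$ of irreducible representations of $U(N)$. They define a probability measure
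$$\mathbb P(\nu)=\frac{c^\nu_{\lambda\mu}\dim V_\nu}{\dim V_\lambda\,\dim V_\mu},\tag{1.1}$$
which is the quantum counterpart of the eigenvalue distribution of a sum of two randomly rotated Hermitian matrices. The same coefficients describe induced representations of symmetric groups.

Biane [7, 8] discovered that the typical shape of $\nu$ is described by free convolution, both for unitary groups with very large weights and for symmetric groups. Bufetov and Gorin [10] treated weights of order $N$; see also [15]. The global fluctuations are Gaussian [11, 24].

For sums of random matrices there is also a local theory. Kargin [19] proved that free convolution is stable at points where the pair of measures is *smooth*, and deduced a local law for the eigenvalues. The scale was reduced in [20, 3] and made optimal in [4]. Che and Landon [12] then proved sine-kernel universality in the bulk, using a diffusion that behaves like Dyson Brownian motion.

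For representations, the discrete sine process has been obtained in models with a determinantal structure. These include the Plancherel measure [9, 18], noncolliding random walks [16] and lozenge tilings [1]. At the edge, Ahn [2] found the Airy process for certain tensor products with many factors. No determinantal structure is known for (1.1) in general, and we know of no microscopic result in the bulk for two general irreducible factors.

The main result of this paper is bulk universality for (1.1). Apart from boundedness and weak convergence of the rescaled factors, its only assumption is the smoothness condition of [19].

We need several definitions to state it. Irreducible representations of $U(N)$ are indexed by signatures $\nu=(\nu_1\ge\dots\ge\nu_N)\in\mathbb Z^N$. We encode $\nu$ by the particle configuration
$$\mathfrak S(\nu)=\{\nu_i-i:\ 1\le i\le N\}\subset\mathbb Z.$$
Moving a particle from $c-1$ to a vacant site $c$ adds a box of content $c$, and we denote the result by $\nu+\square_c$. The reverse move gives $\nu-\square_c$. Put
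$$p_c(\nu)=\frac{\dim V_{\nu+\square_c}}{\dim V_\nu},\qquad q_c(\nu)=\frac{\dim V_{\nu-\square_c}}{\dim V_\nu},$$
with the value $0$ if the move is impossible.

**Definition 1.1.** The *transition measure* of $\nu$ on the scale $M$ is the probability measure $\alpha_\nu=N^{-1}\sum_cp_c(\nu)\delta_{c/M}$.

Up to normalization, this is the Perelomov–Popov measure [23, 10]. For a fixed Young diagram and $N\to\infty$, it becomes Kerov's transition measure.

Write $m_\alpha(z)=\int(s-z)^{-1}\alpha(ds)$. The subordination functions $\omega_1(z),\omega_2(z)$ of a pair $(\alpha_1,\alpha_2)$ are, for $z\in\mathbb C^+$, the unique solution in $\mathbb C^+\times\mathbb C^+$ of
$$m_{\alpha_1}(\omega_1)=m_{\alpha_2}(\omega_2)=\frac1{z-\omega_1-\omega_2};\tag{1.2}$$
see [6]. The common value is the Stieltjes transform $m_\boxplus(z)$ of $\alpha_1\boxplus\alpha_2$. The Jacobian of this system is
$$\Delta=\bigl(m_{\alpha_1}'(\omega_1)-m_\boxplus^2\bigr)\bigl(m_{\alpha_2}'(\omega_2)-m_\boxplus^2\bigr)-m_\boxplus^4 .$$

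**Definition 1.2.** The pair $(\alpha_1,\alpha_2)$ is *smooth* at $x\in\mathbb R$ if:

(i) the limits $\omega_j(x)=\lim_{\eta\downarrow0}\omega_j(x+i\eta)$ exist and lie in $\mathbb C^+$, and

(ii) $\Delta(x)\ne0$.

This is the definition in [19], with denominators cleared in (ii).

**Theorem 1.3.** *Consider a sequence of pairs of signatures $\lambda,\mu$ of length $N$ and of scales $M\to\infty$, with $M/N\to\kappa_\infty\in[0,\infty)$. Assume that $\alpha_\lambda$ and $\alpha_\mu$ are supported in a fixed interval $[-R,R]$ and converge weakly to $\alpha_1$ and $\alpha_2$. Assume that $(\alpha_1,\alpha_2)$ is smooth at $x$, and put*
$$\theta=-\arg\bigl(\kappa_\infty-m_\boxplus(x)\bigr)\in(0,\pi).$$
*Let $\nu$ have the law (1.1). Then, for every sequence of integers $k$ with $k/M\to x$ and all fixed distinct integers $a_1,\dots,a_d$,*
$$\mathbb P\bigl(k+a_1,\dots,k+a_d\in\mathfrak S(\nu)\bigr)\longrightarrow\det\left[\frac{\sin\theta(a_i-a_j)}{\pi(a_i-a_j)}\right]_{i,j=1}^d ,\tag{1.3}$$
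*where the diagonal entries are $\theta/\pi$.*

The case $M=N$ covers signatures with entries $O(N)$, and the case $\kappa_\infty=0$ will give the symmetric groups. No rate of convergence of $\alpha_\lambda$ or $\alpha_\mu$ is needed. Some nondegeneracy is necessary: if $V_\mu$ is trivial, then $\nu=\lambda$ is deterministic.

The proof rests on a variational principle. We regard the square root of the law of $\mathfrak S(\nu)$ in a window as a state of fermions on $\mathbb Z$. Among states of density $\theta/\pi$, the mean amplitude for hopping to a neighboring site is at most $\sin\theta/\pi$. The maximizer is the Fermi sea, whose occupation numbers form the sine process. It is therefore enough to bound the hopping amplitude from below. We do this with a reversible Markov chain for (1.1) that moves one box at a time. Its rates are built from a sum of two matrices with noncommuting entries, and we compute them by proving a local law and a form of quantum unique ergodicity for that sum.

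Several ingredients come from earlier work. The matrices with noncommuting entries are those of [23, 7, 15], and fermionic descriptions of random partitions go back to [21]. Our local law follows the scheme of [22, 20] and uses the stability argument of [19]. Eigenvector overlaps were controlled by two-resolvent estimates in [13]. Guionnet, Huang and Wang [17] showed, for polynomials in Wigner matrices, that such an estimate in expectation on a mesoscopic scale is enough for bulk universality.

The next two propositions show that the assumption of Theorem 1.3 usually holds in the whole bulk. They are essentially known [5, 3], and we include short proofs. In both, the measures have compact support.

**Proposition 1.4.** *Suppose that neither $\alpha_1$ nor $\alpha_2$ is a point mass, and that $m_\boxplus(x+i\eta)$ tends to a point of $\mathbb C^+$ as $\eta\downarrow0$. Then condition (i) holds at $x$.*

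**Proposition 1.5.** *The Jacobian $\Delta$ does not vanish in $\mathbb C^+$. If (i) holds at $x$ and one of the two measures has at least three points in its support, then (ii) holds at $x$.*

We give three applications. The first (Theorem 4.1) is a microscopic version of Biane's theorem on outer products of representations of symmetric groups. The second (Theorem 4.2) allows random factors and more than two factors. The third (Corollary 4.3) gives explicit formulas for staircases, where the two factors are periodic configurations.

Section 2 proves Theorem 1.3, and Section 3 proves the two propositions. Section 4 contains the applications, and Section 5 has concluding remarks.

## 2. Proof of Theorem 1.3

Put $\kappa=M/N$ and $x_0=k/M$, and write $m_\nu$ for $m_{\alpha_\nu}$. Constants in $O(\cdot)$ and $\lesssim$ are uniform along the sequence; in particular, $N$ may be arbitrarily large compared with $M$. We write $\xi\prec b$, or $\xi=O_\prec(b)$, if for all $\epsilon,D>0$ eventually $\mathbb P(|\xi|>M^\epsilon b)\le M^{-D}$. The same notation is used for deterministic $\xi$. Every random quantity to which we apply it is bounded by a fixed power of $M$, so the exceptional events are negligible in expectations.

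Let $O_\nu=\bigcup_{\ell\in\mathfrak S(\nu)}[\ell,\ell+1]$, and define
$$Y_\nu(u)=\exp\int_{O_\nu}\frac{ds}{u-s}=\prod_{\ell\in\mathfrak S(\nu)}\frac{u-\ell}{u-\ell-1}.$$
Weyl's dimension formula gives the partial fraction expansions
$$Y_\nu(u)=1+\sum_c\frac{p_c(\nu)}{u-c}=\frac{\kappa-m_\nu(u/M)}{\kappa},\qquad \frac1{Y_\nu(u)}=1-\sum_c\frac{q_c(\nu)}{u-c}.\tag{2.1}$$
Directly from the definition,
$$Y_{\nu+\square_c}(u)=Y_\nu(u)\bigl(1-(u-c)^{-2}\bigr)^{-1}.\tag{2.2}$$

Let $V=V_\lambda\otimes V_\mu$, and let $\tau$ be the normalized trace on $\operatorname{End}V$. By a *matrix* we mean an operator on $\mathbb C^N\otimes V$, viewed as an $N\times N$ array with entries in $\operatorname{End}V$. Operators on $V$ are identified with scalar matrices. Put
$$\operatorname{tr}X=N^{-1}\sum_aX_{aa}\in\operatorname{End}V,\qquad\langle X\rangle=\tau(\operatorname{tr}X),\qquad\|X\|_p=\langle|X|^p\rangle^{1/p}.$$
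The functional $\langle\cdot\rangle$ is cyclic, but $\operatorname{tr}$ is not.

A matrix is *covariant*, and an operator on $V$ is *invariant*, if it commutes with the diagonal action of $U(N)$. If $X$ is covariant, then $\operatorname{tr}X$ is invariant. Let $\Pi_\nu$ be the isotypic projections in $V$. We identify a function $F(\nu)$ with $\sum_\nu F(\nu)\Pi_\nu$. On such functions, $\tau$ is the expectation $\mathbb E$ under (1.1).

Let $e_{ab}$ be the matrix units, and let $\pi_\lambda,\pi_\mu$ be the actions of $\mathfrak{gl}_N$ on the two factors of $V$. Define
$$A_{ab}=M^{-1}\pi_\lambda(e_{ba}),\qquad B_{ab}=M^{-1}\pi_\mu(e_{ba}),\qquad H=A+B,\qquad G=G(z)=(H-z)^{-1}.$$
The matrices $A,B,H$ are self-adjoint and covariant. We use Pieri's rule $\mathbb C^N\otimes V_\nu=\bigoplus_cV_{\nu+\square_c}$, its dual, and the fact that the Casimir element acts on $V_\nu$ as $\sum_i\nu_i(\nu_i+N+1-2i)$. They have the following standard consequences.

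Let $P_{\nu,c}$ project $\mathbb C^N\otimes\Pi_\nu V$ onto its part of type $\nu+\square_c$. Then $H=\sum(c/M)P_{\nu,c}$ and $\operatorname{tr}P_{\nu,c}=N^{-1}p_c(\nu)\Pi_\nu$. Hence
$$m=m(z):=\operatorname{tr}G(z)$$
is the random variable $m_\nu(z)$. In the same way $\operatorname{tr}f(A)=\int f\,d\alpha_\lambda$, and $\|A\|,\|B\|\le R$. If $X$ is covariant, Schur's lemma gives $\Pi_\nu X\Pi_\nu=\sum_cX_{\nu,c}P_{\nu,c}$, where $X_{\nu,c}$ is an invariant operator on $\Pi_\nu V$ of norm at most $\|X\|$. Therefore
$$\operatorname{tr}(GX)\Pi_\nu=\operatorname{tr}(XG)\Pi_\nu=\sum_c\frac{p_c(\nu)}N\,\frac{X_{\nu,c}}{c/M-z}.\tag{2.3}$$
In particular, on $\Pi_\nu V$ the norm of $\operatorname{tr}(GX)$ is at most $\|X\|\operatorname{tr}|G|$.

Define $(X^T)_{ab}=X_{ba}$ and $X^\flat=\kappa X^T$. Transposition preserves $\|\cdot\|_2$, but not the operator norm. If $X$ is covariant, then $X^T$ commutes with the action on $(\mathbb C^N)^*\otimes V$. Let $\tilde P_{\nu,c}$ project $(\mathbb C^N)^*\otimes\Pi_\nu V$ onto its part of type $\nu-\square_c$. Then
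$$\tilde H:=H^T-\kappa^{-1}=\sum(c/M)\tilde P_{\nu,c},\qquad\operatorname{tr}\tilde P_{\nu,c}=N^{-1}q_c(\nu)\Pi_\nu .$$
Put $\tilde G=(\tilde H-z)^{-1}$. Invariant operators commute with $H$ and with $\tilde H$.

Finally, let $\partial_{ab}=[\pi_\mu(e_{ab}),\,\cdot\,]$ act on matrices entrywise. Then $\tau\circ\partial_{ab}=0$, and
$$\partial_{ab}f(A)=0,\qquad\partial_{ab}f(B)=[f(B),e_{ab}],\qquad\partial_{ab}G=Ge_{ab}BG-GBe_{ab}G.\tag{2.4}$$
Call a function *admissible* if its $C^1$ norm on $[-2R,2R]$ is $O(1)$. Unless stated otherwise, $f$ denotes an admissible function of $A$.

The first lemma replaces the cyclicity of the trace.

**Lemma 2.1.** *For every covariant $X$,*
$$(GX)^\flat=\bigl(X^\flat-\operatorname{tr}(GX)\bigr)\tilde G,\qquad\Pi_\nu X^\flat\tilde P_{\nu,c}=\operatorname{tr}\bigl(G(c/M)X\bigr)\tilde P_{\nu,c},\tag{2.5}$$
*where the last trace is defined by (2.3). Moreover,*
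$$(\kappa-m)(BGf)^\flat=(Gf)^\flat B^\flat-\operatorname{tr}(GB)(Gf)^\flat,\tag{2.6}$$
$$(A^\flat)^2=\kappa(A^2)^\flat+A^\flat-\kappa\operatorname{tr}A,\tag{2.7}$$
*and $\|f(A)^\flat\|+\|f(B)^\flat\|\lesssim1$.*

*Proof.* Covariance of a matrix $Z$ means that $M[H_{ab},Z_{cd}]=\delta_{ad}Z_{cb}-\delta_{bc}Z_{ad}$. Reordering the factors in $\sum_cH_{ac}Z_{cb}$ therefore gives
$$(HZ)^\flat=Z^\flat\tilde H+\operatorname{tr}Z.\tag{2.8}$$
With $Z=GX$ this is the first identity in (2.5). If $q_c(\nu)>0$, then $p_c(\nu)=0$, so $\Pi_\nu GX$ has no pole at $z=c/M$. Multiply the first identity by $\Pi_\nu$ on both sides and take the residue at $c/M$. This gives the second.

Similarly, $(BZ)_{ab}=\sum_cZ_{cb}B_{ac}+M^{-1}\sum_c(\partial_{ca}Z)_{cb}$. For $Z=Gf$, formula (2.4) turns this into
$$(BZ)^T=Z^TB^T+\kappa^{-1}\bigl(m(BZ)^T-\operatorname{tr}(GB)Z^T\bigr),$$
which is (2.6).

The remaining claims involve only one factor, so we may take $V_\mu$ trivial. Then (2.8) with $Z=A$ is (2.7). By (2.5) and (2.1), $f(A)^\flat$ is normal, with eigenvalues $\int f(s)(s-y)^{-1}\alpha_\lambda(ds)$, where $y$ is real and $m_\lambda(y)=\kappa$. For $|y|>2R$ this integral is clearly bounded. For $|y|\le2R$ it equals
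$$\kappa f(y)+\int\frac{f(s)-f(y)}{s-y}\,\alpha_\lambda(ds),$$
which is bounded as well. ∎

For an invariant $F$, define $\nabla F=M[B,F]=-M[A,F]$, so that $(\nabla F)_{ba}=\partial_{ab}F$.

**Lemma 2.2.** *Let $F$ be invariant and $Z$ covariant. Then:*

*(a) $\|F-\tau F\|_2\le\|\nabla F\|_2$;*

*(b) $|\tau(F\operatorname{tr}[A,Z])|\le M^{-1}\|\nabla F\|_2\|Z\|_2$;*

*(c) if $\partial_{ab}Z=\sum_jZ_j'e_{ab}Z_j''$ for all $a,b$, then*
$$\sum_j\tau\bigl(F\operatorname{tr}Z_j'\operatorname{tr}Z_j''\bigr)=-N^{-1}\langle(\nabla F)Z\rangle,\qquad\|\nabla\operatorname{tr}Z\|_2\le N^{-1}\sum_j\|(Z_j')^T(Z_j'')^T\|_2 .$$

*Proof.* (a) The operator $\sum\partial_{ab}\partial_{ba}$ is the Casimir element for the conjugation action on $\operatorname{End}V_\mu$. A nontrivial component of this action has a signature $\beta\neq0$ with $\sum\beta_i=0$. Its eigenvalue is $\sum\beta_i^2+\sum_{i<j}(\beta_i-\beta_j)\ge2N$. The projection of $F$ onto the trivial component is its normalized partial trace over $V_\mu$, which is the scalar $\tau F$ by Schur's lemma. Hence
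$$2N\|F-\tau F\|_2^2\le\sum_{a,b}\|\partial_{ab}F\|_2^2=N\|\nabla F\|_2^2 .$$

(b) By cyclicity, the left side is $|\langle[F,A]Z\rangle|$.

(c) For the first claim, expand $\sum_{a,b}\langle e_{ba}\,\partial_{ab}(FZ)\rangle=0$. For the second, use $\operatorname{tr}(Z'e_{ab}Z'')=N^{-1}\bigl((Z')^T(Z'')^T\bigr)_{ab}$. ∎

From now on $z$ is bounded and $\eta=\Im z\ge M^{-0.6}$, unless stated otherwise. Put
$$\sigma=M^{-1}\eta^{-3/2},\qquad\Lambda=1+\operatorname{tr}|G|+|\kappa-m|^{-1}.$$

**Lemma 2.3.** *Assume that $\mathbb E\Im m\lesssim1$ and $\Lambda\prec1$. Let $G_1,G_2\in\{G,G^*\}$, and let $X$ be an admissible function of $A$ or of $B$. Then*
$$\|\nabla\operatorname{tr}(G_1f)\|_2\prec\sigma,\qquad\|\nabla\operatorname{tr}(G_1XG_2f)\|_2\prec\sigma+\frac{\|G_1XG_2\|_2}{M\eta}.$$

*Proof.* We apply Lemma 2.2(c). For $Z=G_1XG_2f$, the pairs $(Z',Z'')$ are, up to sign,
$$(G_1,\,BZ),\quad(G_1B,\,Z),\quad(G_1XG_2,\,BG_2f),\quad(G_1XG_2B,\,G_2f).$$
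If $X$ is a function of $B$, there are also $(G_1X,G_2f)$ and $(G_1,XG_2f)$. For $Z=G_1f$, only the first two pairs occur.

In each pair, either $Z'\in\{G_1,G_1B\}$ or $Z''\in\{G_2f,BG_2f\}$. Write $N^{-1}=\kappa/M$ and attach $\kappa$ to that factor. By Lemma 2.1, the factor becomes a sum of products of a matrix of norm $O(1/\eta)$ and an invariant operator of norm $O(\Lambda^3)$ on each $\Pi_\nu V$. The invariant operator commutes with $\tilde G$, so it can be placed next to the other member of the pair.

Since $FZ^T=(FZ)^T$ and $Z^TF=(ZF)^T$ for $F\in\operatorname{End}V$, the pair contributes $O_\prec((M\eta)^{-1})$ times the $\|\cdot\|_2$ norm of its other member, plus a negligible term. Finally, $\|G\|_2^2=\mathbb E\Im m/\eta\lesssim1/\eta$. ∎

For $\nu\ne\nu'$, define the symmetric conductances
$$\mathcal C(\nu,\nu')=\|\Pi_\nu A\Pi_{\nu'}\|_2^2 .$$
They vanish unless $\nu+\square_c=\nu'+\square_{c'}$ for some $c\neq c'$. In that case $c$ and $c'$ are unique, $\nu'-\square_c=\nu-\square_{c'}$, and
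$$\mathcal C(\nu,\nu')=\|P_{\nu,c}AP_{\nu',c'}\|_2^2=\kappa^{-2}\|\tilde P_{\nu',c}A^\flat\tilde P_{\nu,c'}\|_2^2 .\tag{2.9}$$
We then say that the edge $(\nu,\nu')$ *adds $c$ and removes $c'$*. For functions of $\nu$,
$$\|\nabla F\|_2^2=M^2\sum_{\nu\ne\nu'}\mathcal C(\nu,\nu')\,|F(\nu)-F(\nu')|^2 .\tag{2.10}$$

**Lemma 2.4.** *Let $\zeta=\log(\kappa-m)$, with $\Im\zeta\in(-\pi,0)$, and let $m_0=\kappa-e^{\mathbb E\zeta}$. If $\mathbb E\Im m\lesssim1$ and $|m_0|\lesssim1$, then $m-m_0\prec\sigma$.*

*Proof.* By symmetry, we may restrict (2.10) to edges with $|c/M-z|\le|c'/M-z|$, at the cost of a factor $2$. On such an edge, (2.2) gives
$$|\zeta(\nu)-\zeta(\nu')|\lesssim M^{-2}|c/M-z|^{-2}\lesssim\sigma .$$
The total conductance of the edges from $\nu$ that add $c$ is at most $R^2\mathbb P(\nu)p_c(\nu)/N$. Hence, if $|F(\nu)-F(\nu')|\le K(\nu)|\zeta(\nu)-\zeta(\nu')|$ on all edges, Lemma 2.2(a) yields
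$$\operatorname{Var}F\lesssim M^{-2}\,\mathbb E\bigl[K^2\operatorname{tr}|G|^4\bigr]\le\sigma^2\,\mathbb E\bigl[K^2\,\Im m\bigr].$$

Taking $F=\zeta$, we see that $\xi=\min(|m-m_0|,1)$ satisfies $\mathbb E\xi^2\lesssim\sigma^2$. For $F=\xi^p$ we may take $K=C_p(\xi+\sigma)^{p-1}\mathbf 1_{\{|m|\le C\}}$, because $\xi=1$ at both ends of an edge when $|m|$ is large. Thus
$$\mathbb E\xi^{2p}\le(\mathbb E\xi^p)^2+C_p'\sigma^2\,\mathbb E(\xi+\sigma)^{2p-2}.$$
By induction $\mathbb E\xi^{2p}=O_p(\sigma^{2p})$ for every $p$, and Markov's inequality finishes the proof. ∎

We now use smoothness. Fix a constant $\eta_0$ that is large compared with $1+R+|x|$. By Definition 1.2 and Proposition 1.5, the solutions of (1.2) at $z=x+i\eta$, $0\le\eta\le\eta_0$, form a compact curve in $\mathbb C^+\times\mathbb C^+$ on which $\Delta\neq0$. The functions $m_\lambda,m_\mu$ converge to $m_{\alpha_1},m_{\alpha_2}$ locally uniformly in $\mathbb C^+$, together with their derivatives. As in [19, Proposition 2.4], the implicit function theorem therefore applies uniformly on
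$$\mathcal D=\{z:\ |\Re z-x_0|\le M^{-1/8},\ 0\le\Im z\le\eta_0\}.$$
It gives a solution $w_1(z),w_2(z)$ of system (1.2) for the pair $(\alpha_\lambda,\alpha_\mu)$. This solution is uniformly Lipschitz on $\mathcal D$, and $w_j(z)-\omega_j(x+i\Im z)\to0$ uniformly. It also gives $\epsilon_0>0$ with the following property.

**(S)** A pair within distance $\epsilon_0$ of $(w_1,w_2)$ that satisfies the system up to an error $\delta$ is within $O(\delta)$ of $(w_1,w_2)$.

Put $\mathfrak m(z)=m_\lambda(w_1(z))$ and $g(z)=(A-w_1(z))^{-1}$. On $\mathcal D$, the quantities $\Im w_j$ and $\Im\mathfrak m$ are bounded below, and we take $\epsilon_0$ small compared with them.

**Proposition 2.5.** *Uniformly for $z\in\mathcal D$ with $\eta\ge M^{-0.6}$,*
$$m-\mathfrak m\prec\sigma,\qquad\Lambda\prec1,\qquad\langle Gf\rangle-\operatorname{tr}(gf)\prec\sigma^2 .\tag{2.11}$$
*If also $\eta\le M^{-1/2}$, then*
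$$\mathbb E|m-\mathfrak m|^2\prec\sigma^3 .\tag{2.12}$$

*Proof.* Suppose first that the assumptions of Lemma 2.3 hold at $z$. Let $F$ be a function of $\nu$ with values in $[\frac12,\frac32]$. Put $\langle Z\rangle_F=\langle FZ\rangle/\mathbb EF$ and
$$\hat w_1=z-\frac{\langle GB\rangle_F}{\langle G\rangle_F},\qquad\hat w_2=z-\frac{\langle GA\rangle_F}{\langle G\rangle_F}.$$
Then $\langle G\rangle_F=(z-\hat w_1-\hat w_2)^{-1}$. Lemma 2.2(c) with $Z=Gf$ gives
$$\tau\bigl(F\,[m\operatorname{tr}(BGf)-\operatorname{tr}(GB)\operatorname{tr}(Gf)]\bigr)=-N^{-1}\langle(\nabla F)Gf\rangle .$$

Substitute $BG=1+(z-A)G$, and move $z-A$ to the right end of the trace by Lemma 2.2(b), applied to $Fm$. Then factor the expectations by Lemmas 2.2(a) and 2.3; these apply also to $\operatorname{tr}(GB)=1+\operatorname{tr}(G(z-A))$. Since $M^{-1}\|G\|_2\lesssim\sigma\eta$, we obtain
$$\langle G\rangle_F\bigl(\operatorname{tr}f-\langle Gf\,(A-\hat w_1)\rangle_F\bigr)\prec\sigma^2+\sigma\eta\|\nabla F\|_2 .$$
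If the $\hat w_j$ lie in a fixed compact subset of $\mathbb C^+$, we may divide by $\langle G\rangle_F$ and replace $f$ by $f\,(A-\hat w_1)^{-1}$. This gives
$$\langle Gf\rangle_F-\operatorname{tr}\bigl((A-\hat w_1)^{-1}f\bigr)\prec\sigma^2+\sigma\eta\|\nabla F\|_2 .\tag{2.13}$$
The same holds with $A$ and $B$ exchanged. Taking $f=1$, we see that $(\hat w_1,\hat w_2)$ satisfies system (1.2) for $(\alpha_\lambda,\alpha_\mu)$ up to this error.

Now take $F=1$, and consider the deterministic conditions
$$|(\hat w_1,\hat w_2)-(w_1,w_2)|\le\epsilon_0,\qquad|m_0-\mathfrak m|\le\epsilon_0 .\tag{2.14}$$
At $\eta=\eta_0$, the quantities $\Lambda$ and $\zeta$ are bounded and $|\hat w_j-z|\le2R$. So (2.13) applies, and every limit point of $(\hat w_1,\hat w_2)$ solves (1.2). By uniqueness and Lemma 2.4, the left sides of (2.14) tend to zero at this height.

Suppose that (2.14) holds on the vertical segment from $z$ up to height $\eta_0$. Then $\mathbb Em$ is bounded there, and Lemma 2.4 gives $m-m_0\prec\sigma$ at each point of the segment. Since
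$$\operatorname{tr}|G(z)|\lesssim\sum_{j\ge0}\Im m(\Re z+i2^j\eta),$$
we get $\Lambda\prec1$. Now (2.13) and (S) give $\hat w_j-w_j\prec\sigma^2$, and hence (2.11). In particular, the left sides of (2.14) are $O_\prec(\sigma)=o(1)$, with constants independent of $z$. By continuity, (2.14) holds down to $\eta=M^{-0.6}$. This proves (2.11).

For (2.12), fix $\epsilon>0$ and let $F-1$ be the truncation to $[-\frac12,\frac12]$ of $\Re(m-\mathbb Em)/(M^\epsilon\sigma)$. By (2.10) and Lemma 2.3, $\|\nabla F\|_2\lesssim1$. The weight $F$ changes $\hat w_j$ by $O_\prec(\sigma)$, so (S) still applies. Since $\eta\le\sigma$, we conclude that $\langle G\rangle_F-\mathfrak m\prec\sigma^2$, and therefore
$$\mathbb E\bigl[(F-1)(m-\mathbb Em)\bigr]\prec\sigma^2 .$$
By (2.11), the truncation acts only on a negligible event. Hence $\operatorname{Var}\Re m\prec M^\epsilon\sigma^3$. The imaginary part is treated in the same way, and $|\mathbb Em-\mathfrak m|^2\prec\sigma^4$. ∎

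The rest of the proof takes place in a window slightly shorter than $\sqrt M$. Put
$$W=\lfloor M^{0.49}\rfloor,\qquad\eta_*=W/M,\qquad\varphi_z(X)=\frac{\operatorname{tr}(|g(z)|^2X)}{\operatorname{tr}|g(z)|^2}.$$
The next lemma says that $A$ and $A^2$, compressed to a spectral window of $H$ of width $\eta_*$, are nearly scalar.

**Lemma 2.6.** *Let $z\in\mathcal D$ with $\Im z=\eta_*$, and let $X=A^j-\varphi_z(A^j)$ with $j\in\{1,2\}$. Then $\|GXG\|_2\prec1/\eta_*$.*

*Proof.* Write $\eta=\eta_*$, so that $\sigma\asymp M^{-0.235}$. Let $z_2\in\{z,\bar z\}$, and put $G_2=G(z_2)$ and $g_2=g(z_2)$, where $w_j(\bar z)=\overline{w_j(z)}$. The number $D=\|GXG_2\|_2$ is the same in both cases. Define
$$\mathcal L(Z)=\langle GXG_2Z\rangle,\qquad J=\mathcal L(A-w_1(z_2)),\qquad J'=\mathcal L(B-w_2(z_2)),$$
$$e_0=1+\frac{\sigma D}{M\eta},\qquad e=e_0+\sigma^2\bigl(|\mathcal L(1)|+|J|+|J'|\bigr).$$
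Lemma 2.2(c) with $F=1$ and $Z=GXG_2f$ gives
$$\tau\bigl[m\operatorname{tr}(BZ)-\operatorname{tr}(GB)\operatorname{tr}Z+\operatorname{tr}(GXG_2)\operatorname{tr}(BG_2f)-\operatorname{tr}(GXG_2B)\operatorname{tr}(G_2f)\bigr]=0 .$$

Eliminate $B$ by the resolvent identities, as before. This produces the terms $\tau[m\operatorname{tr}(XG_2f)]$ and $\tau[\operatorname{tr}(GX)\operatorname{tr}(G_2f)]$. They are $O_\prec(1)$, by (2.3), $\Lambda\prec1$ and $\|G\|_1\prec1$. In the other terms, move $A$ to the right end by Lemma 2.2(b), and factor the expectations by Lemmas 2.2(a) and 2.3. The total error is $O_\prec(e_0)$.

The first two terms then become $-\langle G\rangle\,\mathcal L(f\,(A-\hat w_1))$. By (2.11), the last two become $J\operatorname{tr}(g_2f)+O_\prec(e)$. Replacing $f$ by $f\,(A-\hat w_1)^{-1}$, we find
$$\mathfrak m\,\mathcal L(f)=J\operatorname{tr}(gg_2f)+O_\prec(e).\tag{2.15}$$
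If $X$ were a function of $B$, the only additional terms would be $\tau[\operatorname{tr}(GX)\operatorname{tr}(G_2f)-m\operatorname{tr}(XG_2f)]=O_\prec(1)$. By symmetry, (2.15) therefore has an analogue for $\mathcal L(f(B))$, with $J'$ and $w_2$ in place of $J$ and $w_1$.

Suppose that $z_2=\bar z$. By the choice of $X$, we have $\operatorname{tr}(|g|^2X)=0$ and $\operatorname{tr}((g-g^*)X)=0$. So (2.11) gives
$$\mathcal L(1)=\frac{\langle(G-G^*)X\rangle}{2i\eta}\prec\frac{\sigma^2}\eta .$$
Equation (2.15) with $f=1$ and its analogue give $|J|+|J'|\prec\sigma^2/\eta+e$. Since $\sigma^4/\eta\lesssim1$, it follows that $e\prec e_0$. Now (2.15) with $f=X$ gives $\mathcal L(X)\prec e_0$.

Suppose that $z_2=z$. Then $J+J'=\langle GX\rangle+\mathcal L(1)/\mathfrak m$. Combining this with (2.15) for $f=1$ and with its analogue, we get
$$\bigl(m_\lambda'(w_1)-\mathfrak m^2\bigr)J-\mathfrak m^2J'\prec e,\qquad-\mathfrak m^2J+\bigl(m_\mu'(w_2)-\mathfrak m^2\bigr)J'\prec e .$$
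The determinant of this system tends to $\Delta(x)\ne0$. Hence $J$, $J'$ and $\mathcal L(1)$ are $O_\prec(e)$, so $e\prec e_0$. Again (2.15) gives $\mathcal L(X)\prec e_0$.

Putting the two cases together,
$$\eta^2D^2=\langle(\Im G)X(\Im G)X\rangle=\tfrac12\Re\bigl(\langle GXG^*X\rangle-\langle GXGX\rangle\bigr)\prec1+\frac{\sigma}{M\eta^2}\,\eta D .$$
Since $\sigma/(M\eta^2)\asymp M^{-0.215}$, this gives $\eta D\prec1$. ∎

We can now compute the rates of the chain. Evaluate $w=w_1$, $\mathfrak m$, $g$ and $\varphi$ at the real point $x_0$, and put
$$\kappa-\mathfrak m=re^{-i\vartheta},\qquad t=\kappa/r,\qquad\hat p_c=tp_c,\qquad\hat q_c=q_c/t,\qquad v=\varphi(A^2)-\varphi(A)^2 .$$
Here $\vartheta\to\theta$ and $r\asymp1$. Also $v\asymp1$, because $\alpha_1$ is not a point mass; otherwise $\omega_2(z)-z$ would be a real constant, contrary to (i).

Let $I=\{c\in\mathbb Z:|c-k|\le W\}$. For $c\in I$, let $\mathcal E_c$ be the set of edges that add $c$ and remove some $c'$ with $|c'-k|>2W$. Put $\hat{\mathcal C}=(Nt/v)\,\mathcal C$, and define relative errors $\varepsilon_c,\varepsilon_c'$ by
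$$\begin{aligned}\sum_{\nu':\,(\nu,\nu')\in\mathcal E_c}\hat{\mathcal C}(\nu,\nu')&=\mathbb P(\nu)\,\hat p_c(\nu)\bigl(1+\varepsilon_c(\nu)\bigr),\\ \sum_{\nu:\,(\nu,\nu')\in\mathcal E_c}\hat{\mathcal C}(\nu,\nu')&=\mathbb P(\nu')\,\hat q_c(\nu')\bigl(1+\varepsilon'_c(\nu')\bigr).\end{aligned}\tag{2.16}$$
When the prefactor vanishes, so does the left side, and we set the error equal to zero.

**Lemma 2.7.** $\displaystyle\sum_{c\in I}\mathbb E\bigl[\hat p_c\,\varepsilon_c^2+\hat q_c\,(\varepsilon_c')^2\bigr]\prec M^{-0.01}$.

*Proof.* Below, $X$ ranges over $\{A,A^2\}$, and $X^\circ=X-\varphi(X)$. Let $z\in\mathcal D$ with $\Im z=\eta_*$, and let $Q_z$ be the spectral projection of $H$ onto $[\Re z-2\eta_*,\Re z+2\eta_*]$. Then $\langle Q_z\rangle\lesssim\eta_*$ and $|\varphi_z(X)-\varphi(X)|\lesssim|z-x_0|$. So Lemma 2.6 gives
$$\|Q_zX^\circ Q_z\|_2^2\prec\eta_*^2+\eta_*|\Re z-x_0|^2 .\tag{2.17}$$
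Write $Q=Q_{x_0+i\eta_*}$ and $a=\varphi(A)$.

*Adding a box.* Let $P=P_{\nu,c}$. By (2.9), the first sum in (2.16), with $\mathcal C$ in place of $\hat{\mathcal C}$, equals
$$\|PA^\circ(1-Q)\|_2^2=v\|P\|_2^2+\bigl\langle P\bigl((A^2)^\circ-2aA^\circ\bigr)\bigr\rangle-\|PA^\circ Q\|_2^2 .$$
We have $Nt\|P\|_2^2=\mathbb P(\nu)\hat p_c(\nu)$ and $P\le Q$. The Cauchy–Schwarz inequality therefore gives $|\varepsilon_c|\,\|P\|_2\lesssim\sum_X\|PX^\circ Q\|_2$. Since $Nt\asymp M$,
$$\sum_{c\in I}\mathbb E\,\hat p_c\varepsilon_c^2\lesssim M\sum_X\|QX^\circ Q\|_2^2\prec M\eta_*^2\le M^{-0.02}.$$

*Removing a box.* Define $T_X=\kappa\varphi(X)+\operatorname{tr}(gX^\circ)$. This number is real, because $\operatorname{tr}(|g|^2X^\circ)=0$. Put $s=\operatorname{tr}|g|^2$. The identities $\operatorname{tr}g=\mathfrak m$ and $|g|^2|A-w|^2=1$ give $w=a-\bar{\mathfrak m}/s$ and $sv=1-|\mathfrak m|^2/s$. Consequently
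$$T_A=\kappa a+sv,\qquad T_{A^2}=(v+a^2)(\kappa-\mathfrak m)+\operatorname{tr}A+w(sv+a\mathfrak m).$$
Expanding, we find $\kappa T_{A^2}+T_A-\kappa\operatorname{tr}A-T_A^2=v|\kappa-\mathfrak m|^2$. So (2.7) can be written as
$$(A^\flat-T_A)^2=vr^2+\kappa\bigl((A^2)^\flat-T_{A^2}\bigr)+(1-2T_A)(A^\flat-T_A).\tag{2.18}$$

Let $\tilde P=\tilde P_{\nu',c}$, and let $\tilde Q$ be the analogue of $Q$ for $\tilde H$. By (2.9), the second sum in (2.16) is
$$\frac{Nt}{v\kappa^2}\,\|\tilde P(A^\flat-T_A)(1-\tilde Q)\|_2^2 .$$
The constant $vr^2$ in (2.18) contributes exactly $(N/t)\|\tilde P\|_2^2=\mathbb P(\nu')\hat q_c(\nu')$. Since $A^\flat$ is bounded, we get as before
$$|\varepsilon_c'|\,\|\tilde P\|_2\lesssim\|\tilde PA^\flat(\tilde Q-\tilde P)\|_2+\sum_X\|\tilde P(X^\flat-T_X)\tilde P\|_2 .$$
Square this, multiply by $N/t\asymp M\kappa^{-2}$, and sum over $\nu'$ and $c\in I$. By (2.9), the first term contributes $O(M\|QA^\circ Q\|_2^2)=O_\prec(M^{-0.02})$.

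For the second term, put $\Phi(z)=\operatorname{tr}(G(z)X^\circ)-\operatorname{tr}(gX^\circ)$, where $g$ is still evaluated at $x_0$. If $q_c(\nu)>0$, then $m_\nu(c/M)=\kappa$. By (2.5), it therefore remains to bound
$$\sum_\nu\sum_{c\in I}\hat q_c(\nu)\,\|\Phi(c/M)\Pi_\nu\|_2^2 ,\tag{2.19}$$
where only terms with $q_c(\nu)>0$ are included.

Let $\eta'=M^{-1/2}$ and $z'=x_0+i\eta'$. Linear interpolation between $z'$ and $\bar z'$ gives, on $\Pi_\nu V$ and for $y=c/M$,
$$\Phi(y)=\frac{(y-\bar z')\Phi(z')-(y-z')\Phi(z')^*}{2i\eta'}+|y-z'|^2\operatorname{tr}\bigl(G(y)|G(z')|^2X^\circ\bigr).\tag{2.20}$$
For $c\in I$, the coefficients in the first term are bounded. By (2.11) and Lemmas 2.2(a) and 2.3, $\|\Phi(z')\|_2\prec M^{-1/4}$. By (2.1),
$$\sum_{c\in I}\hat q_c\lesssim W\,|\kappa-m(x_0+i\eta_*)|^{-1}\prec W.$$
So the first term in (2.20) contributes $O_\prec(WM^{-1/2})=O_\prec(M^{-0.01})$ to (2.19).

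For the last term we use the orthogonality relation of Clark [14]. As $y$ ranges over the roots of $m_\nu(y)=\kappa$, the functions $(\,\cdot-y)^{-1}$ are orthogonal in $L^2(\alpha_\nu)$, since their inner products are difference quotients of $m_\nu$. By (2.1), their squared norms are $m_\nu'(y)=rM/\hat q_c(\nu)$. By (2.3) and Bessel's inequality for functions with values in a Hilbert space, the last term in (2.20) contributes at most a constant times
$$M\eta'^4\sum_{\nu,c}\frac{\|P_{\nu,c}X^\circ P_{\nu,c}\|_2^2}{|c/M-z'|^4}.$$
The terms with $|c/M-x_0|>M^{-1/8}$ give $O(M^{-1/2})$. Cover the remaining range by intervals of length $\eta_*$, and apply (2.17) on each. The result is $O_\prec(M\eta_*\eta'+M\eta'^3)=O_\prec(M^{-0.01})$. ∎

We turn to the variational argument. Let $\xi(\nu)=(\mathfrak S(\nu)-k)\cap[-W-1,W]$, and let $\mathsf P$ be the law of this configuration. In the fermionic Fock space over $\ell^2(\mathbb Z)$, define the unit vector
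$$\Psi=\sum_{\xi=\{\xi_1<\dots<\xi_l\}}\sqrt{\mathsf P(\xi)}\;\delta_{\xi_1}\wedge\dots\wedge\delta_{\xi_l}.$$
Let $\psi(f)$ be the annihilation operators and $\psi_a=\psi(\delta_a)$. The matrix $\gamma(a,b)=(\psi_b\Psi,\psi_a\Psi)$ is real and symmetric, and for $f\in\ell^2(\mathbb Z)$,
$$(f,\gamma f)=\|\psi(f)\Psi\|^2,\qquad(f,(1-\gamma)f)=\|\psi(f)^*\Psi\|^2 .\tag{2.21}$$

Let $h$ be the operator on $\ell^2(\mathbb Z)$ with Fourier multiplier $\cos(\cdot)-\cos\vartheta$, and let $h_\pm\ge0$ be its positive and negative parts. Put $L=W/\log M$ and $\chi(u)=e^{-u^2/L^2}$. Let $\phi$ be the operator of multiplication by $\phi(a)=\chi(a+\frac12)^{1/2}$.

**Proposition 2.8.** $\operatorname{Tr}(h_-\phi\gamma\phi)+\operatorname{Tr}\bigl(h_+\phi(1-\gamma)\phi\bigr)\to0$.

*Proof.* Fix $c\in I$ and put $b=c-k$. If $b-1\in\xi$ and $b\notin\xi$, let $\xi^+$ be obtained from $\xi$ by moving the particle from $b-1$ to $b$. A move between neighboring sites produces no sign in the wedge product, so
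$$\gamma(b-1,b)=\sum_\xi\sqrt{\mathsf P(\xi)\mathsf P(\xi^+)} .$$
For $(\nu,\nu')\in\mathcal E_c$, the removed box lies outside the window, and hence $\xi(\nu')=\xi(\nu)^+$. By (2.16), summing over the edges in $\mathcal E_c$ of positive conductance with $\xi(\nu)=\xi$,
$$\mathsf P(\xi)\ge\sum\frac{\hat{\mathcal C}(\nu,\nu')}{\hat p_c(\nu)(1+\varepsilon_c(\nu))},\qquad\mathsf P(\xi^+)\ge\sum\frac{\hat{\mathcal C}(\nu,\nu')}{\hat q_c(\nu')(1+\varepsilon_c'(\nu'))}.$$
Since $p_c(\nu)q_c(\nu+\square_c)=1$, formulas (2.1) and (2.2) give
$$\hat p_c(\nu)\hat q_c(\nu')=\bigl(1-(c-c')^{-2}\bigr)^{-1}\le1+2W^{-2}.$$

Now use the Cauchy–Schwarz inequality, the bound $\gamma(b-1,b)\le1$, and the convexity inequality $(1+\varepsilon)^{-1/2}(1+\varepsilon')^{-1/2}\ge1-\varepsilon/2-\varepsilon'/2$. We obtain
$$\begin{aligned}\gamma(b-1,b)+W^{-2}&\ge\sum_{\mathcal E_c}\hat{\mathcal C}(\nu,\nu')\,\frac{(1-\varepsilon_c(\nu))+(1-\varepsilon_c'(\nu'))}2\\&=\tfrac12\,\mathbb E\bigl[\hat p_c(1-\varepsilon_c^2)+\hat q_c(1-(\varepsilon_c')^2)\bigr].\end{aligned}\tag{2.22}$$
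The errors enter quadratically, so Lemma 2.7 allows us to sum them over the whole window.

Define the random signed measure
$$\mathsf m=\tfrac12\sum_c(\hat p_c+\hat q_c)\,\delta_{c-k}-\cos\vartheta\;\mathbf 1_{O_\nu-k}(s)\,ds .$$
Let $y(u)=tY_\nu(k+u)=(\kappa-m(x_0+u/M))/r$, and let $\mathcal Q(y)=\frac12(y-y^{-1})-\cos\vartheta\log y$. By (2.1), $\mathcal Q(y(u))$ differs from $\int(u-s)^{-1}\mathsf m(ds)$ by a real constant. Hence
$$\int\chi\,d\mathsf m=-\frac1\pi\,\Im\int_{\mathbb R+iL}\chi(u)\,\mathcal Q(y(u))\,du .$$

On this line, $|y|+|y|^{-1}\le M^C(1+|u|)^2$, because $\Im m(z)\gtrsim\Im z/(1+|z|)^2$. Taking imaginary parts in (2.1) gives similar polynomial bounds for $\hat p_c$ and $\hat q_c$. The Gaussian decay of $\chi$ therefore makes the regions $|\Re u|>W$ and $|s|>W$ negligible.

For $|\Re u|\le W$, we use the fact that $e^{-i\vartheta}$ is a critical point of $\mathcal Q$. By (2.11) and (2.12),
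$$\mathbb E\bigl|\mathcal Q(y(u))-\mathcal Q(e^{-i\vartheta})\bigr|\prec\sigma^3+\eta_*^2\lesssim M^{-0.7},$$
which is $o(1/L)$. Since $\mathcal Q(e^{-i\vartheta})=-i(\sin\vartheta-\vartheta\cos\vartheta)$, we conclude that
$$\mathbb E\int\chi\,d\mathsf m=\frac{\sin\vartheta-\vartheta\cos\vartheta}\pi\int_{\mathbb R}\chi+o(1).\tag{2.23}$$

We have $\phi(b-1)\phi(b)=e^{-1/(4L^2)}\chi(b)$ and $\sum_a|\phi(a)^2-\int_a^{a+1}\chi|=O(1/L)$. Thus (2.22) and Lemma 2.7 give
$$\operatorname{Tr}(h\phi\gamma\phi)=\sum_b\phi(b-1)\phi(b)\gamma(b-1,b)-\cos\vartheta\sum_a\phi(a)^2\gamma(a,a)\ge\mathbb E\int\chi\,d\mathsf m-o(1).$$
The diagonal entries of $h_+$ equal $(\sin\vartheta-\vartheta\cos\vartheta)/\pi$, so the right side of (2.23) is $\operatorname{Tr}(h_+\phi^2)+o(1)$. The nonnegative quantity in the proposition equals $\operatorname{Tr}(h_+\phi^2)-\operatorname{Tr}(h\phi\gamma\phi)$, and therefore tends to zero. ∎

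*Proof of Theorem 1.3.* Let $S$ be the projection in $\ell^2(\mathbb Z)$ onto the frequencies in $[-\theta,\theta]$. Its kernel is the one in (1.3). Along our sequence, $\phi\to1$ strongly, and $h_\pm^{1/2}$ converge in norm. The limit of $h_+^{1/2}$ has dense range in $\operatorname{ran}S$, and the limit of $h_-^{1/2}$ has dense range in $\ker S$. Since the trace of a positive operator dominates its norm, Proposition 2.8 and (2.21) give
$$\psi(f)\Psi\to0\quad(f\in\ker S),\qquad\psi(f)^*\Psi\to0\quad(f\in\operatorname{ran}S).\tag{2.24}$$

The probability in (1.3) is $(\Psi,\psi_{a_1}^*\psi_{a_1}\cdots\psi_{a_d}^*\psi_{a_d}\Psi)$. Write $\psi_a=\psi(S\delta_a)+\psi((1-S)\delta_a)$. Using the anticommutation relations, move the operators in (2.24) to the right and their adjoints to the left. Every term that still contains an operator tends to zero. By Wick's formula, the remaining scalar is $\det[S(a_i,a_j)]$. ∎

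## 3. Proofs of Propositions 1.4 and 1.5

In this section $m=m_\boxplus(z)$, $\eta=\Im z$ and $g_j(s)=(s-\omega_j)^{-1}$. Taking imaginary parts in (1.2) gives
$$\int|g_j|^2\,d\alpha_j=\frac{\Im m}{\Im\omega_j},\qquad\Im\omega_1+\Im\omega_2=\eta+\frac{\Im m}{|m|^2}.$$
Consequently,
$$\int|g_j-m|^2\,d\alpha_j=|m|^2\,\frac{\Im\omega_{3-j}-\eta}{\Im\omega_j}.\tag{3.1}$$

*Proof of Proposition 1.4.* The limit of $m$ is nonzero and the supports are compact, so $\omega_j(x+i\eta)$ stays bounded as $\eta\downarrow0$. At any limit point, $\Im\omega_1+\Im\omega_2>0$; say $\Im\omega_1>0$. Since $\alpha_1$ is not a point mass, the left side of (3.1) with $j=1$ has a positive limit. Hence $\Im\omega_2>0$ as well.

The limit points therefore solve $m_{\alpha_j}(\omega_j)=m_\boxplus(x)$ in $\mathbb C^+$, and these solutions form a discrete set. The set of limit points is connected, so it is a single point. ∎

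*Proof of Proposition 1.5.* We have $m_{\alpha_j}'(\omega_j)-m^2=\int(g_j-m)^2\,d\alpha_j$. By (3.1),
$$|\Delta+m^4|\le|m|^4\Bigl(1-\frac\eta{\Im\omega_1}\Bigr)\Bigl(1-\frac\eta{\Im\omega_2}\Bigr).$$
Both factors lie in $[0,1)$ when $\eta>0$, so $\Delta\neq0$ in $\mathbb C^+$.

If (i) holds and $\Delta(x)=0$, then equality holds at $\eta=0$. For each $j$, the values of $g_j-m$ on the support of $\alpha_j$ then lie on a line. But $g_j$ maps $\mathbb R$ injectively into a circle, so each support has at most two points. ∎

## 4. Applications

The first application concerns symmetric groups. Let $\lambda$ and $\mu$ be Young diagrams with $n_1$ and $n_2$ boxes, and let $f^\lambda$ denote the number of standard tableaux of shape $\lambda$. Induce the product of the corresponding irreducible representations from $S_{n_1}\times S_{n_2}$ to $S_{n_1+n_2}$. The relative dimensions of the isotypic components are
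$$\mathbb P(\nu)=\frac{c^\nu_{\lambda\mu}\,f^\nu}{\binom{n_1+n_2}{n_1}f^\lambda f^\mu}.\tag{4.1}$$
Kerov's transition measure of $\lambda$ on the scale $M$ gives mass $f^{\lambda+\square_c}/((n_1+1)f^\lambda)$ to the point $c/M$. The usual scale is $M=\sqrt{n_1+n_2}$.

**Theorem 4.1.** *Let $M\to\infty$, and let $\lambda,\mu$ have at most $RM$ rows and columns. Assume that their Kerov transition measures converge weakly to a pair that is smooth at $x$. If $\nu$ has the law (4.1), then $\{\nu_i-i:i\ge1\}$ satisfies (1.3) with $\theta=-\arg(-m_\boxplus(x))$.*

*Proof.* Pad the diagrams with zeros to obtain signatures of length $N$. For a fixed diagram, $\dim V_\lambda\sim f^\lambda N^{|\lambda|}/|\lambda|!$ as $N\to\infty$. Hence (1.1) tends to (4.1), and $\alpha_\lambda,\alpha_\mu$ tend to Kerov's measures, in total variation. For each member of the sequence, choose $N\ge M^2$ so large that these three distances are at most $1/M$. Then apply Theorem 1.3 with $\kappa_\infty=0$. ∎

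If the free convolution is the standard semicircle law, then $\theta=\arccos(x/2)$. This is the local limit found for the Plancherel measure in [9, 18].

Because Theorem 1.3 requires only weak convergence of the factors, it can be applied conditionally.

**Theorem 4.2.** *(a) Theorem 1.3 remains true for random $\lambda,\mu$, if $\alpha_\lambda,\alpha_\mu$ are supported in $[-R,R]$ and converge weakly in probability to deterministic $\alpha_1,\alpha_2$, and if (1.1) is the conditional law of $\nu$.*

*(b) Fix $l\ge2$, and let $M,N$ be as in Theorem 1.3. Let $\nu$ be a component of $V_{\lambda^1}\otimes\dots\otimes V_{\lambda^l}$, chosen with probability proportional to its isotypic dimension. Assume that the $\alpha_{\lambda^j}$ have uniformly bounded supports and converge weakly to $\alpha_j$. If $(\alpha_1\boxplus\dots\boxplus\alpha_{l-1},\alpha_l)$ is smooth at $x$, then (1.3) holds, with $m_\boxplus$ the Stieltjes transform of $\alpha_1\boxplus\dots\boxplus\alpha_l$.*

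*Proof.* (a) Every subsequence has a further subsequence along which the transition measures converge almost surely. Apply Theorem 1.3 conditionally and use bounded convergence.

(b) For two factors, $\alpha_\nu$ is supported in $[-2R,2R]$ and converges in probability to $\alpha_1\boxplus\alpha_2$. This is the law of large numbers of [8, 10]. It also follows from the argument at height $\eta_0$ in Proposition 2.5, which does not use smoothness and applies to every $x$ in a bounded interval. By induction, a random component of the first $l-1$ factors satisfies the assumption of (a). Given this component, $\nu$ has the law (1.1), by associativity of the tensor product. ∎

In our last application the particles of both factors occupy every second site of an interval.

**Corollary 4.3.** *Let $\lambda=\mu=(M-1,M-2,\dots,1,0)$ and $M\to\infty$.*

*(a) For the tensor product of representations of $U(M)$, (1.3) holds for $|x-\frac12|<\sqrt2$, with*
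$$\cos\theta=\frac1{2\sqrt{(2-x)(1+x)}} .$$

*(b) For the outer product of representations of symmetric groups, (1.3) holds for $|x|<\sqrt3$, with*
$$\cos\theta=\frac x{\sqrt{12-3x^2}} .$$

*Proof.* In both cases $\alpha_1=\alpha_2$, so $\omega_1=\omega_2=(z-1/m_\boxplus)/2$.

(a) By (2.1), $1-m_{\alpha_1}(z)=\sqrt{(z+1)/(z-1)}$. It follows that $y=1-m_\boxplus$ solves
$$(2-z)y^2-y+1+z=0 .$$

(b) Here $-1/m_{\alpha_1}(z)=\sqrt{z^2-1}$. It follows that $y=-1/m_\boxplus$ solves
$$3y^2-2zy+4-z^2=0 .$$

In the stated ranges the roots are nonreal, and $\Re y/|y|$ is the stated value of $\cos\theta$. The support of $\alpha_1$ is $[-1,1]$, so Propositions 1.4 and 1.5 give smoothness. ∎

## 5. Conclusion

A typical Littlewood–Richardson component has discrete sine statistics at every point where the free convolution of the two limiting transition measures is smooth. This holds for unitary and for symmetric groups, whatever the microscopic structure of the factors. If neither limit is a point mass and one of them has at least three points in its support, the result covers every point where the Stieltjes transform of the convolution has a finite nonreal boundary value.

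We have not treated the edges of the limit shape, where the Airy process is expected. The variational argument there would need sharper forms of Proposition 2.5 and Lemma 2.6. We have also left out the semiclassical regime $M/N\to\infty$.
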